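\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{On the Threshold between Advection and Vortex Stretching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Okamoto--Sakajo--Wunsch models $\partial_t\omega+au\partial_x\omega=\omega\partial_xu$, $\partial_xu=H\omega$. Elgindi and Jeong constructed self-similar $C^\alpha$ singularities on the line when $|a|\alpha$ is small. We construct such singularities for every $0<\alpha<1$ and every $a\le1/\alpha$. We then show that $a\alpha=1$ is the exact threshold on the circle once $a$ exceeds an absolute constant $a_0$: all mean-zero $C^\alpha$ data give global solutions if and only if $a\alpha\ge1$. In particular, for $a\ge a_0$ every smooth mean-zero periodic solution is global, with no assumption on sign, symmetry or size. For every $a\ge1$, including De Gregorio's model, we obtain the same threshold among mean-zero data with exactly two zeros. The case of general data with $1\le a<a_0$ remains open.
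\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Synopsis}

The equation
\begin{equation}\label{eq:main}
\partial_t\omega+a\,u\,\partial_x\omega=\omega\,\partial_xu,\qquad \partial_xu=H\omega,\qquad
H\omega(x)=\frac1\pi\,p.v.\!\int_\R\frac{\omega(y)}{x-y}\,dy,
\end{equation}
is a one-dimensional model of the vorticity equation in which the parameter $a$ weighs advection against vortex stretching. The cases $a=0$ and $a=1$ are due to Constantin, Lax and Majda \cite{CLM} and to De Gregorio \cite{DG}. The whole family was introduced by Okamoto, Sakajo and Wunsch \cite{OSW}. Smooth periodic solutions are conjectured to be global when $a\ge1$.

Elgindi and Jeong \cite{EJ} found that low regularity weakens advection: however large $a$ is, there are self-similar $C^\alpha$ singularities if $|a|\alpha$ is small enough. In this paper we remove the smallness and ask where the phenomenon stops. The singularities exist up to $a\alpha=1$. On the circle, and for large $a$, no singularity of any kind is possible from that point on. The second statement proves the regularity conjecture for all large $a$.

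\subsection{Earlier work}

\subsubsection{Singularities from smooth data}

Blow-up was proved for $a=0$ in \cite{CLM}, for $a<0$ by Castro and C\'ordoba \cite{CaCo}, and for small $|a|$ in \cite{EJ}. Chen, Hou and Huang \cite{CHH} proved it for $a=1$ on the line. Huang, Qin, Wang and Wei \cite{HQWW} constructed self-similar profiles with nonzero finite slope at the origin for all $a\le1$, and Huang and Li \cite{HL} reached these profiles from $C_c^\infty$ data. Hou, Qin and Song proved blow-up on the circle for all $0<a<1$ \cite{HQS}, and on the line for $a$ slightly below $3/2$ \cite{HQS2}. The singularities on the line for $a=1$ and for $a$ near $3/2$ are expanding: their length scale tends to infinity.

\subsubsection{Singularities from H\"older continuous data}

Theorem 3 of \cite{EJ} gives exactly self-similar $C^\alpha$ solutions when $1/\alpha$ is an integer and $|a|\alpha$ is small.\footnote{The theorems of \cite{EJ} are stated with $2\omega\partial_xu$ on the right-hand side, so the parameter there is twice ours.} Their stability was studied in \cite{EGM,CHH}. Zheng \cite{Z} extended the construction to all $0<\alpha<1$, still with $|a|\alpha$ small. For $a=1$ on the circle, Chen \cite{C} obtained blow-up in $C^\alpha$ for every $\alpha<1$.

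\subsubsection{Global regularity}

For $a=1$, solutions are global near the equilibrium $-\sin x$ (Jia, Stewart and \v Sver\'ak \cite{JSS}) and for a class of data of one sign (Lei, Liu and Ren \cite{LLR}). Chen \cite{C} treated periodic odd data with one sign on a half period, under an integral condition. The closest results to ours are those of Hou, Qin and Song. In \cite{HQS} they prove global existence on the circle for $a\ge1/2$ and odd $H^1$ data such that $-Cx^{1/a}\le\omega_0\le0$ on $(0,\pi)$ and $H\omega_0\le0$ at the zeros in $(0,\pi)$. The exponent $1/a$ thus already appears in that class. In \cite{HQS2} they treat a similar class on the line for $a\ge2$. To our knowledge, global regularity for all smooth data was not known for any finite value of $a$.

\subsection{The setting and the main results}

We consider \eqref{eq:main} on $\R$ and on $\T=\R/2\pi\mathbb Z$, with the normalization $u(t,0)=0$. Functions on $\T$ are regarded as periodic functions on $\R$, and \emph{periodic vorticities are always assumed to have mean zero}. Our first result extends \cite[Theorem 3]{EJ} and \cite{Z}.

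\begin{theorem}\label{thm:profile}
Let $0<\alpha<1$ and $a\le1/\alpha$. There are $\beta\ge-a$, $1<p<\infty$ and an odd function $\Omega\in C^\alpha\cap L^p(\R)$, with $\Omega\le0$ on $\R^+$ and $\lim_{z\to0^+}z^{-\alpha}\Omega(z)<0$, such that
\begin{equation}\label{eq:ss}
\omega(t,x)=\frac1{1-t}\,\Omega\Big(\frac x{(1-t)^\beta}\Big)
\end{equation}
solves \eqref{eq:main} for $0\le t<1$. If $a\alpha<1/2$, the singularity is focusing, that is, $\beta>0$. If $a\alpha=1$, then $\beta=-a$ and $\Omega$ has compact support.
\end{theorem}

The second result identifies the threshold on the circle.

\begin{theorem}\label{thm:circle}
There are absolute constants $a_0$ and $C$ such that the following holds.
\begin{enumerate}
\item[(i)] If $a\ge a_0$, then every $\omega_0\in C^{1/a}(\T)$ gives a global solution, and
\[
\sup_{t\ge0}\,\max_x\,\partial_xu(t,x)\le Ca^3[\omega_0]_{1/a}.
\]
Smooth data remain smooth for all time.
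\item[(ii)] If $a>0$, $0<\alpha<1$ and $a\alpha<1$, then the solution with data $-\sgn(\sin x)|\sin x|^\alpha$ blows up in finite time.
\end{enumerate}
Hence, for $a\ge a_0$ and $0<\alpha<1$, all $C^\alpha(\T)$ solutions are global if and only if $a\alpha\ge1$.
\end{theorem}

The new part is (i). Part (ii) is the argument of \cite{HQS} applied to H\"older data. We deduce (i) from the following estimate, which holds on both domains and says that regions of fast stretching are long.

\begin{theorem}\label{thm:long}
Let $a\ge a_0$. Let $\omega_0\neq0$ belong to $C^{1/a}(\T)$, or to $C^{1/a}\cap L^p(\R)$ for some $1<p<\infty$. Set $A=C_0a^3[\omega_0]_{1/a}$, where $C_0$ is an absolute constant. If $\partial_xu(t,x)=M>0$ at some time in the lifespan of the solution, then
\[
\partial_xu(t,z)\ge\frac M2\qquad\text{whenever}\quad|z-x|\le\frac12\Big(\frac MA\Big)^a.
\]
\end{theorem}

\begin{corollary}\label{cor:focus}
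If $a\ge a_0$, every solution of the form \eqref{eq:ss} with $0\ne\Omega\in C^{1/a}\cap L^p(\R)$ has $\beta\le-a$. In particular it is not focusing.
\end{corollary}

\begin{remark}
The solutions of Theorem \ref{thm:profile} with $a\alpha=1$ have $\beta=-a$. So the corollary and the exponent $a$ in Theorem \ref{thm:long} are sharp, and Theorem \ref{thm:circle}(i) fails on the line.
\end{remark}

Our last result covers every $a\ge1$, at the price of a sign condition. No symmetry is assumed. When $a=1$, the space $C^{1/a}$ is understood to consist of the Lipschitz functions.

\begin{theorem}\label{thm:two}
Let $a\ge1$ and $\omega_0\in C^{1/a}(\T)$. Suppose that $\omega_0\le0$ on $[0,\ell_0]$ and $\omega_0\ge0$ on $[\ell_0,2\pi]$, and that $H\omega_0\le0$ at every zero of $\omega_0$ other than $0$ and $\ell_0$. Then the solution is global. In particular, it is global whenever $\omega_0\in C^{1/a}(\T)$ has exactly two zeros.
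\end{theorem}

The data in Theorem \ref{thm:circle}(ii) have exactly two zeros. Thus $a\alpha=1$ is the threshold in this class for every $a\ge1$.

\subsection{A toy computation}

The following heuristic explains the threshold; it is not used in the proofs. Suppose that $\partial_xu$ is nearly equal to a constant $M(t)>0$ on an interval. There, differences of $\omega$ grow at the rate $M$ and distances grow at the rate $aM$. So the $C^\alpha$ seminorm grows at the rate $(1-a\alpha)M$, which is nonpositive exactly when $a\alpha\ge1$.

We shall also see that $M'\le M^2/2$ along particle trajectories. The length $M^a$ therefore grows at most half as fast as the interval itself. One may hope that an interval of length comparable to $M^a$, on which the solution is nearly constant, persists for all time. On the circle this bounds $M$.

The difficulty is that the vorticity outside the interval is not controlled. It distorts the interval and may push into it.

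\subsection{The main steps in the proofs}

\begin{enumerate}
\item \emph{A Riccati equation with a signed remainder.} The function $F=\partial_xu+i\omega$ satisfies $D_tF=F^2/2-aQ$, where $Q\ge0$ is the integral of the squared second divided differences of $u$. The positivity and its Lagrangian use go back to Bauer, Kolev and Preston \cite{BKP}. See \cite{SV} for a related identity, and \cite{HQS,HQS2} for the use of this structure when $a>0$.

\item \emph{A monotone fixed-point problem.} For Theorem \ref{thm:profile} we adapt the scheme of \cite{HQWW}. When $\alpha<1$, monotonicity of $x^{-\alpha}|\Omega|$ alone defines a compact invariant set, and the sign of the blow-up rate follows from integrability of the fixed point.

\item \emph{A modulus of continuity attached to every expanding point.} For Theorem \ref{thm:long} we propagate a modulus of continuity for $F$ on the interval of radius $(M/A)^a$ around each point where $\partial_xu=M>0$. We argue at the first time of breakdown, in the manner of Kiselev, Nazarov and Volberg \cite{KNV}. Two observations control the exterior. First, its influence is measured by $Q$, while $aQ$ decreases $M$ and so shrinks the interval. Second, the modulus is imposed around all points at once, and this bounds $\partial_xu$ from above just outside the interval.

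\item \emph{One-sided moments.} For Theorem \ref{thm:two} we estimate a singular moment of $\omega$ just below the critical exponent, as Chen \cite{C} and Hou, Qin and Song \cite{HQS} did for odd data. We treat the two sides of the zero separately. This is possible because the rest of the vorticity induces a concave velocity.
\end{enumerate}

\subsection{Organization of the paper}

Section \ref{sec:lag} contains the Lagrangian preliminaries. Theorem \ref{thm:profile} is proved in Section \ref{sec:profile}. Theorem \ref{thm:long}, Theorem \ref{thm:circle}(i) and Corollary \ref{cor:focus} are proved in Section \ref{sec:strong}. Theorem \ref{thm:circle}(ii) and Theorem \ref{thm:two} are proved in Section \ref{sec:all}. Section \ref{sec:open} describes what is left open. The Appendix contains two calculus lemmas.

\subsubsection*{Notation}

We write $u_x=\partial_xu$ and $D_t=\partial_t+au\partial_x$, and $[f]_\alpha$ for the H\"older seminorm. Divided differences are denoted by
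\[
u[x,y]=\frac{u(x)-u(y)}{x-y},\qquad u[x,y,z]=\frac{u[x,y]-u[x,z]}{y-z};
\]
they are symmetric in their arguments. The positive constants $C$, $c$ and those implicit in $\lesssim$ are absolute in Section \ref{sec:strong} and the Appendix. Elsewhere they may depend on $a$, $\alpha$ and the function under consideration.

\section{The equation along particle trajectories}\label{sec:lag}

\subsection{Local theory}

For $0<\alpha<1$, let $\mathcal X^\alpha$ denote $C^\alpha(\T)$ or $C^\alpha\cap L^p(\R)$ with $1<p<\infty$. The Hilbert transform is bounded on $\mathcal X^\alpha$, and $[Hf]_\alpha\le C\alpha^{-1}[f]_\alpha$ with an absolute constant for $\alpha\le1/2$. We use the following standard facts, which come from the particle trajectory method \cite[Chapter 4]{MB} and the logarithmic bound for $\|H\omega\|_\infty$; see also \cite{EJ,C}.

Each $\omega_0\in\mathcal X^\alpha$ gives a unique solution, locally bounded in $\mathcal X^\alpha$, on a maximal interval $[0,T)$. If $T<\infty$, then $\|\omega(t)\|_\infty$ is unbounded. Higher regularity of the data persists on $[0,T)$. If $\omega_0^n\to\omega_0$ in $\mathcal X^{\alpha'}$ for some $\alpha'>0$, and $T'<T$, then $\omega^n$ exists on $[0,T']$ for large $n$, and $\omega^n\to\omega$, $u^n_x\to u_x$ uniformly there.

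We call a solution \emph{smooth} if its data belong to $C^\infty(\T)$ or $C_c^\infty(\R)$. Any $\omega_0\in\mathcal X^\alpha$ is a limit in $\mathcal X^{\alpha/2}$ of smooth data with $[\omega_0^n]_\alpha\le2[\omega_0]_\alpha$. Pointwise inequalities may therefore be proved for smooth solutions and passed to the limit.

Let $X(t,x)$ be the flow of $au$, and put
\[
Y(t,x)=\exp\Big(-\frac12\int_0^tu_x(\tau,X(\tau,x))\,d\tau\Big).
\]
Then
\begin{equation}\label{eq:lag}
\omega(t,X)=\omega_0\,Y^{-2},\qquad \partial_xX=Y^{-2a}.
\end{equation}

\subsection{The Riccati equation}

Set
\[
F=u_x+i\omega,\qquad Q(x)=\frac1{2\pi^2}\iint_{\R^2}u[x,y,z]^2\,dy\,dz .
\]

\begin{lemma}\label{lem:riccati}
Every smooth solution satisfies
\begin{equation}\label{eq:riccati}
D_tF=\tfrac12F^2-aQ.
\end{equation}
\end{lemma}

\begin{proof}
The imaginary part is \eqref{eq:main}. Applying $H$ to \eqref{eq:main} gives
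\[
D_tu_x=H(\omega H\omega)-a\big(H(u\omega_x)-uH\omega_x\big).
\]
The first term is $(u_x^2-\omega^2)/2$ by the Tricomi identity, and the bracket is $Q$ by Lemma \ref{lem:comm}.
\end{proof}

The next lemma is the convexity mechanism used in \cite{HQS,HQS2}.

\begin{lemma}\label{lem:convex}
Let $a\ge0$ and $\omega_0\in\mathcal X^\alpha$. Then $Y$ is convex in $t$, and $|F(0,x)|\,Y(t,x)\ge|\omega_0(x)|$. On $\T$, if $T<\infty$, there is a point $x_*$ with
\[
\omega_0(x_*)=0,\qquad H\omega_0(x_*)>0,\qquad Y(t,x_*)\le1-t/T\quad\text{for } 0\le t<T.
\]
\end{lemma}

\begin{proof}
For smooth solutions, \eqref{eq:riccati} gives along each trajectory
\[
Y''=\Big(\frac{\omega^2}4+\frac{aQ}2\Big)Y\ge0,\qquad (|F|^2Y^2)'=-2aQ\,u_xY^2 .
\]
Since $Y'=-u_xY/2$ is nondecreasing, $u_x$ is positive on an initial time interval, possibly empty, and nonpositive afterwards. On that interval $|\omega_0|/Y=|\omega|Y\le|F|Y\le|F(0,x)|$. Afterwards $Y$ is nondecreasing. This proves the first two claims, and both pass to the limit.

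If $T<\infty$, then by \eqref{eq:lag} there are $t_n\to T$ and $x_n\to x_*$ with $Y(t_n,x_n)\to0$. Convexity gives $Y(t,x_n)\le1-t/t_n+Y(t_n,x_n)$ for $t\le t_n$, so $Y(t,x_*)\le1-t/T$. The lower bound for $Y$ forces $\omega_0(x_*)=0$, and $H\omega_0(x_*)=-2Y'(0,x_*)\ge2/T$.
\end{proof}

\section{Self-similar blow-up in the range $a\alpha\le1$}\label{sec:profile}

Fix $0<\alpha<1$ and $a\le1/\alpha$. We look for an odd vorticity equal to $-w$ on $\R^+$, where $w=x^\alpha f$ and $f$ belongs to
\[
\mathcal D=\{f:\R^+\to[0,1]\ \text{nonincreasing}\}.
\]
Put $\varphi=w/x$ and $M=\frac2\pi\int_0^\infty\varphi\in[0,\infty]$. When $M<\infty$, the velocity is
\[
U(x)=\frac1\pi\int_0^\infty w(y)\log\Big|\frac{x+y}{x-y}\Big|\,dy=x\,(M-S(x)),
\]
where
\[
S(x)=\frac1\pi\int_0^\infty k(y/x)\,\varphi(y)\,dy,\qquad k(r)=2-r\log\Big|\frac{1+r}{1-r}\Big|.
\]
Since $k(r)=O(r^{-2})$ at infinity, $S$ is defined for every $f\in\mathcal D$. We shall use the elementary bound
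\begin{equation}\label{eq:log}
\log\Big|\frac{1+r}{1-r}\Big|\ge2\min(r,1/r).
\end{equation}

\subsection{The fixed-point problem}

\begin{lemma}\label{lem:S}
Uniformly in $f\in\mathcal D$, we have $|S(x)|\le Cx^\alpha$ and $[S]_\alpha\le C$. If $f\ne0$, then $S$ is locally absolutely continuous, $S'$ is locally bounded below by a positive constant on $(0,\infty)$, and $S(\infty)=M$.
\end{lemma}

\begin{proof}
The first bound holds because $\int_0^\infty|k(r)|r^{\alpha-1}dr<\infty$. For $1/2\le\lambda\le1$,
\[
|S(x)-S(\lambda x)|\le\frac{x^\alpha}\pi\int_0^\infty|k(r)-k(r/\lambda)|\,r^{\alpha-1}dr\lesssim x^\alpha(1-\lambda)^\alpha,
\]
since the only singularity of $k$ is logarithmic. Together these give $[S]_\alpha\le C$.

The function $\varphi$ is nonincreasing and tends to zero, so $\varphi(y)=\mu((y,\infty))$ almost everywhere for a nonnegative measure $\mu$. By Fubini's theorem,
\[
S(x)=\frac1\pi\int x\,K(z/x)\,d\mu(z),\qquad K(r)=\int_0^rk=r+\frac{1-r^2}2\log\Big|\frac{1+r}{1-r}\Big|.
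\]
With $r=z/x$, \eqref{eq:log} gives
\[
\partial_x\big(xK(z/x)\big)=\frac{1+r^2}2\log\Big|\frac{1+r}{1-r}\Big|-r\ge\min(r^3,1/r).
\]
Moreover $xK(z/x)$ tends to $0$ as $x\to0$ and to $2z$ as $x\to\infty$. The remaining claims follow from Tonelli's theorem and monotone convergence.
\end{proof}

Let $g=1-aS$ and $L=\sup\{x:g(x)>0\}\in(0,\infty]$. Define $\mathcal Rf=0$ on $[L,\infty)$, and
\begin{equation}\label{eq:R}
\mathcal Rf(x)=g(x)^{1/a}E(x),\qquad E(x)=\exp\Big(-(1-a\alpha)\int_0^x\frac{S(y)}{y\,g(y)}\,dy\Big),\qquad 0<x<L.
\end{equation}
When $a=0$, the factor $g^{1/a}$ is replaced by $e^{-S}$. Because $a\alpha\le1$, both factors are nonincreasing, and both tend to $1$ at the origin. Thus $\mathcal Rf\in\mathcal D$, $\mathcal Rf$ is continuous, and $\mathcal Rf(0^+)=1$.

\begin{lemma}
The map $\mathcal R$ has a fixed point in $\mathcal D$.
\end{lemma}

\begin{proof}
By Helly's theorem, $\mathcal D$ is a compact convex subset of $L^1(e^{-x}dx)$. Suppose that $f_n\to f$ almost everywhere. Then $S_n\to S$ pointwise by dominated convergence. For $x<L$, the functions $g_n$ are eventually bounded below on $(0,x)$, so $\mathcal Rf_n(x)\to\mathcal Rf(x)$. For $x>L$, strict monotonicity gives $g(x)<0$, so $\mathcal Rf_n(x)=0$ eventually. Hence $\mathcal R$ is continuous, and Schauder's theorem applies.
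\end{proof}

\subsection{Properties of the fixed point}

From now on $f=\mathcal Rf$.

\begin{lemma}\label{lem:M}
We have $\alpha<M<\infty$. If $L=\infty$, then $a\alpha<1$, and for some $\delta>0$
\begin{equation}\label{eq:decay}
w(x)\lesssim x^{-\delta}\min(1,g(x+1)),\qquad x\ge1.
\end{equation}
\end{lemma}

\begin{proof}
If $L<\infty$, then $a>0$, $M$ is finite, and $M>S(L)=1/a\ge\alpha$.

Let $L=\infty$. The function $S/g$ increases to a limit $m\in(0,\infty]$. By \eqref{eq:R}, $w$ decays like a negative power of $x$ whenever $a\alpha<1$ and $(1-a\alpha)m>\alpha$. It decays faster than every power if also $m=\infty$. If $M=\infty$, then $a\le0$ and $m=1/|a|$. So $w$ has power decay, which contradicts $M=\infty$. Hence $M<\infty$ and $aM\le1$.

Suppose that $aM<1$. Then $g$ is bounded above and away from zero, and
\[
(1-a\alpha)m-\alpha=\frac{M-\alpha}{1-aM}.
\]
If $M\le\alpha$, then $(1-a\alpha)S/g\le\alpha$ everywhere. This gives $w\ge c$ on $[1,\infty)$, contradicting $M<\infty$. So $M>\alpha$, and both $a\alpha<1$ and \eqref{eq:decay} follow.

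Suppose that $aM=1$. Then $g=aU/x$ and $m=\infty$. By \eqref{eq:log},
\[
U(x)\ge\frac2{\pi x}\int_0^xy\,w(y)\,dy\ge\frac cx,\qquad x\ge1.
\]
If $a\alpha=1$, then $w=(aU)^\alpha\ge cx^{-\alpha}$ for $x\ge1$. The same inequality then gives $U\ge cx^{1-\alpha}$, so $w\to\infty$, again contradicting $M<\infty$. Hence $a\alpha<1$ and $M=1/a>\alpha$. Finally $g\ge cx^{-2}$ while $w$ decays faster than every power, which gives \eqref{eq:decay}.
\end{proof}

\begin{lemma}\label{lem:holder}
The function $w$ belongs to $C^\alpha([0,\infty))$.
\end{lemma}

\begin{proof}
On compact subsets of $[0,L)$ this follows from \eqref{eq:R} and Lemma \ref{lem:S}. If $L=\infty$, then for $x\ge1$ and $x\le x'\le x+1$,
\[
|\log w(x)-\log w(x')|\lesssim\frac{|x-x'|^\alpha}{\min(1,g(x+1))},
\]
and \eqref{eq:decay} finishes the proof.

Let $L<\infty$. Near $L$ we have $g\ge c(L-x)$ by Lemma \ref{lem:S}, so $|E'|\lesssim1/(L-x)$. We claim that if $g_+^{1/a}$ is $C^\delta$ near $L$, then so is $w$. Indeed, $g^{1/a}\lesssim(L-x)^\delta$ in that case. For $x<x'$ with $x'-x\le(L-x)/2$,
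\[
g(x)^{1/a}|E(x)-E(x')|\lesssim(L-x)^{\delta-1}(x'-x)\lesssim(x'-x)^\delta .
\]
For the other pairs, both $w(x)$ and $w(x')$ are $O((x'-x)^\delta)$. This proves the claim.

By Lemma \ref{lem:S} the claim applies with $\delta=\alpha\min(1,1/a)$. Thus $w$ is H\"older continuous, $U$ is $C^1$, and $g$ is Lipschitz near $L$. Since $1/a\ge\alpha$, the claim now applies with $\delta=\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
The function $w$ is locally absolutely continuous on $[0,\infty)$. Differentiating \eqref{eq:R} gives
\[
\frac{xw'}w=\alpha-\frac{xS'+(1-a\alpha)S}{1-aS}=\frac{\alpha-S-xS'}{1-aS}\qquad\text{on }(0,L).
\]
Since $U=x(M-S)$, this is the equation
\[
\big((1-aM)x+aU\big)w'=(\alpha-M+U')\,w,
\]
which holds trivially beyond $L$. Let $\Omega$ be the odd extension of $-w/(M-\alpha)$, and set
\[
\beta=\frac{1-aM}{M-\alpha}=-a+\frac{1-a\alpha}{M-\alpha}.
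\]
With $V=U/(M-\alpha)$ we have $V'=H\Omega$ and $\Omega+(\beta x+aV)\Omega'=V'\Omega$. This says that \eqref{eq:ss} solves \eqref{eq:main}. Lemmas \ref{lem:M} and \ref{lem:holder} give $\Omega\in C^\alpha\cap L^p$ for large $p$, the bound $\beta\ge-a$, and the assertions for $a\alpha=1$.

If $a\le0$, then clearly $\beta>0$. If $a>0$, then $Y(t,0)=(1-t)^{M/(2M-2\alpha)}$ is convex by Lemma \ref{lem:convex}. So $M\le2\alpha$, and $\beta>0$ when $2a\alpha<1$.
\end{proof}

\section{Global regularity for strong advection}\label{sec:strong}

Throughout this section $a\ge16$, $\alpha=1/a$ and $\varepsilon=\alpha^2$. We use a parameter $0<\eta\le2^{-10}$. The constants $C$ and $c$ depend neither on $\eta$ nor on $a$. At the end we fix $\eta$ small, and then $a_0$ large.

\subsection{The modulus of continuity}

Define
\[
b(r)=(1-2\varepsilon)r^{1/8}+\varepsilon r^\alpha+\varepsilon r^{3\alpha/2}\quad(0\le r\le1),\qquad b(r)=1\quad(r\ge1),
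\]
and, for arguments in $(0,1)$,
\[
\gamma(r)=\frac{rb'(r)}{b(r)},\qquad\theta(s)=1-b(s),\qquad h(s)=\frac{sb'(s)}{\theta(s)}.
\]
The term $r^\alpha$ accommodates the data. The other two terms make the effective exponent $\gamma$ larger than $\alpha$, and this produces damping.

All three exponents lie in $[\alpha,1/8]$ and the coefficients sum to one. So $\gamma$ is nondecreasing with values in $[\alpha,1/8]$, and
\begin{equation}\label{eq:b}
b(r)\ge\min(1,r^{1/8}),\qquad b(\lambda r)\le\lambda^{1/8}b(r)\ \ (\lambda\ge1),\qquad\frac{1-s}{16}\le\theta(s)\le1-s.
\end{equation}
Direct computation gives, for $0<r<1$,
\begin{equation}\label{eq:gain}
(\gamma(r)-\alpha)\,b(r)\ge\frac{r^{1/8}+\alpha\varepsilon r^{3\alpha/2}}{32},\qquad
\int_0^r\frac{b(\tau)^2}\tau\,d\tau\lesssim r^{1/4}+\alpha\varepsilon r^{2\alpha},
\end{equation}
where the second bound uses $\varepsilon^2/\alpha=\alpha\varepsilon$.

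\begin{lemma}\label{lem:h}
Let $0<s<1$ and $0<r\le2s/\theta(s)$. Then $1/\theta(s)\lesssim1+h(s)$. If $r\ge1$, then $1/\theta(s)\lesssim h(s)$. If $r<1$, then $\gamma(r)b(s)/\theta(s)\lesssim h(s)$.
\end{lemma}

\begin{proof}
If $s\ge1/33$, then $sb'(s)\ge s^{1/8}/16\ge c$, and all the claims follow. If $s<1/33$, then $\theta(s)\ge2/33$ and $r\le33s<1$. Since $r^{7/8}b'(r)$ is nonincreasing, $\gamma(r)\le\gamma(33s)\le2\gamma(s)$. It remains to note that $h=\gamma b/\theta$.
\end{proof}

Fix a smooth solution and a number $A>0$. At time $t$, consider a point $x$ with $M=u_x(x)>0$ and two distinct points $y,y'$. Put
\[
\rho=\Big(\frac MA\Big)^a,\qquad\ell=|y-y'|,\qquad s=\frac{\max(|y-x|,|y'-x|)}\rho.
\]
We call $(x,y,y')$ \emph{admissible} if $s<1$. For an admissible triple, set
\begin{equation}\label{eq:ratio}
\theta=\theta(s),\qquad r=\frac\ell{\rho\theta},\qquad R(t,x,y,y')=\frac{\theta\,|F(y)-F(y')|}{\eta M\,b(r)}.
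\end{equation}
Note that $\ell\le2s\rho$, so Lemma \ref{lem:h} applies to $r$ and $s$.

\begin{proposition}\label{prop:main}
There are absolute constants $\eta$ and $a_0$ with the following property. If $a\ge a_0$ and $A\ge2[F(0,\cdot)]_\alpha/(\eta\varepsilon)$, then $R<1$ for all admissible triples throughout the lifespan of the solution.
\end{proposition}

The next three subsections prove this proposition.

\subsection{The first time of breakdown}

We first check that $\eta Mb(r)/\theta\ge\eta\varepsilon A\ell^\alpha$. For $r\le1$, use $b(r)\ge\varepsilon(\ell/\rho)^\alpha$ and $M=A\rho^\alpha$. For $r\ge1$, use $\ell\le2\rho$. Hence $R\le1/2$ at $t=0$.

On a compact time interval, $F$ is bounded and Lipschitz, with constant $N$ say. By \eqref{eq:b}, $b(r)\ge(\ell/2\rho)^{1/8}$, so
\[
R\le\frac{2N}\eta\,\theta\,\frac{M^{a-1}}{A^a}\Big(\frac\ell{2\rho}\Big)^{7/8}.
\]
On the set $\{R\ge1/2\}$, therefore, $M$, $\theta$ and $\ell$ are bounded away from zero. On the line, $u_x$ tends to zero uniformly at infinity. So this set is compact, modulo translation by periods in the case of $\T$.

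Suppose that the proposition fails. Then there is a first time $t_*>0$ at which $R=1$ for some admissible triple $(x,y,y')$. At that time $R\le1$ for all admissible triples. We let $x,y,y'$ move with the flow, and we shall show that $R$ must have exceeded $1$ just before $t_*$.

The function $s$ is a maximum of two functions of time. Its left derivative at $t_*$ is the derivative of one of them that attains the maximum, and we label the points so that this one is $|y-x|/\rho$. All quantities are homogeneous under the scalings of \eqref{eq:main}, and only differences of $u$ will appear. We may therefore choose units and the origin so that, at time $t_*$,
\[
x=0,\qquad M=\rho=A=1,\qquad|y'|\le|y|=s.
\]
The letters $s,\theta,r,\ell$ and $h=h(s)$ now refer to this triple at time $t_*$. By \eqref{eq:riccati},
\begin{equation}\label{eq:mu}
\mu:=\frac{M'}M=\frac12-D,\qquad D:=\frac{\omega(0)^2}2+aQ(0)\ge aQ(0).
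\end{equation}

\subsection{Estimates at the time of breakdown}

\begin{lemma}\label{lem:local}
At time $t_*$ the following hold.
\begin{enumerate}
\item[(a)] For $|z|\le\sigma<1$ we have $|F(z)-F(0)|\le2\eta\,b(\sigma)/\theta(\sigma)$. For $|z|\le1/2$ we have $|F(z)-F(0)|\le32\eta$.
\item[(b)] For $z,z'$ in $I=[-\frac{1+s}2,\frac{1+s}2]$ we have $|F(z)-F(z')|\le64\eta\,\theta^{-1}b(|z-z'|/\theta)$.
\item[(c)] $u_x\le2$ on $[-2,2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound $R\le1$ for the triple $(0,z,0)$ gives
\[
|F(z)-F(0)|\le\frac{\eta\,b(\sigma/\theta(\sigma))}{\theta(\sigma)}.
\]
If $\sigma\le1/2$, then $\theta(\sigma)\ge1/32$ and $b(32\sigma)\le2b(\sigma)$. If $\sigma\ge1/2$, then $b(\sigma)\ge1/2$. This proves (a). Part (b) follows in the same way from the triple $(0,z,z')$, because $\theta(\frac{1+s}2)\ge\theta/32$.

For (c), suppose that $M_1=u_x(z)>2$ with $|z|\le2$. The radius attached to $z$ is $M_1^a\ge4$. So the triple $(z,0,z)$ is admissible, with parameter $s$ at most $1/2$. It follows that $M_1-1\le32\eta M_1<M_1/2$, a contradiction.
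\end{proof}

The next lemma says that particles leave the interval of radius $\rho$. Part (c) above is essential here, because $Q$ does not control point values of $u$.

\begin{lemma}\label{lem:out}
If $a$ is large enough, then $u[0,y]-\mu\ge(1+D)/8$.
\end{lemma}

\begin{proof}
Write $p(z)=u[0,z]$. We claim that $p(y)\ge3/4-C\sqrt{Q(0)}$. For $|z|\le1/2$ we have $p(z)\ge1-32\eta$ by Lemma \ref{lem:local}(a). By symmetry, it remains to consider $1/2<y<1$.

Take $z\in(y,y+\frac1{32})$ and $z'\in(0,\frac12)$. By Lemma \ref{lem:local}(c), $yp(y)\ge zp(z)-\frac1{16}$. Hence
\[
p(y)\ge1-32\eta-\tfrac18-2|p(z)-p(z')|\ge\tfrac34-4\,|u[0,z,z']|.
\]
Averaging over $z$ and $z'$ proves the claim. By \eqref{eq:mu}, $\sqrt{Q(0)}\le(1+D)/\sqrt a$. Therefore $p(y)-\mu\ge\frac14+D-C(1+D)/\sqrt a$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:dQ}
Let $B=(Q(0)+\eta^2)/\theta^2$. Then $|Q(y)-Q(y')|\lesssim B$. If $r<1$, then
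\[
|Q(y)-Q(y')|\lesssim B\,(\gamma(r)-\alpha)\,b(r).
\]
\end{lemma}

\begin{proof}
Write $K_v(z,z')=u[v,z,z']$, and let $\Sigma(v,\lambda)$ be the square $[v-\lambda,v+\lambda]^2$. If $|v|\le s$ and $\lambda\le\theta/2$, then $[v-\lambda,v+\lambda]\subset I$. So Lemma \ref{lem:dd}(i), Lemma \ref{lem:local}(b) and \eqref{eq:gain} give
\begin{equation}\label{eq:near}
\iint_{\Sigma(v,\lambda)}K_v^2\lesssim\frac{\eta^2}{\theta^2}\Big[\Big(\frac\lambda\theta\Big)^{1/4}+\alpha\varepsilon\Big(\frac\lambda\theta\Big)^{2\alpha}\Big].
\end{equation}
The oscillation of $u_x$ on $I$ is at most $m=64\eta/\theta$. Apply Lemma \ref{lem:dd}(ii) with $v=0$, $w=y$ and $\delta=\lambda=\theta/2$. It shows that the integral of $(K_y-K_0)^2$ outside $\Sigma(y,\theta/2)$ is $O(B)$. Together with \eqref{eq:near} this gives $Q(y)\lesssim B$. In the same way $Q(y')\lesssim B$. This proves the first claim and, by \eqref{eq:gain}, the second one for $r\ge2^{-8}$.

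Let $r<2^{-8}$ and $\lambda=\theta r^{3/4}$. Then $\ell=\theta r\le\lambda\le\theta/4$, and $\Sigma(y',\lambda)\subset\Sigma(y,2\lambda)$. By \eqref{eq:near},
\[
\iint_{\Sigma(y',\lambda)}\big(K_y^2+K_{y'}^2\big)\lesssim B\big(r^{3/16}+\alpha\varepsilon r^{3\alpha/2}\big).
\]
Lemma \ref{lem:dd}(ii), with $v=y$, $w=y'$ and $\delta=\ell$, gives
\[
\iint_{\R^2\setminus\Sigma(y',\lambda)}(K_{y'}-K_y)^2\lesssim\frac\ell\lambda\big(Q(y)+m^2\big)\lesssim r^{1/4}B.
\]
By the Cauchy--Schwarz inequality, the exterior of the square contributes $O(r^{1/8}B)$ to $Q(y)-Q(y')$. Adding the two contributions and using \eqref{eq:gain} finishes the proof.
\end{proof}

\subsection{The contradiction}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Assume that $a\ge\eta^{-2}$, so that $Q(0)\le\eta^2D$ and $B\le\eta^2(1+D)/\theta^2$. Primes denote left derivatives at $t_*$ along the flow. By \eqref{eq:riccati},
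\begin{equation}\label{eq:dF}
\big(\log|F(y)-F(y')|\big)'\le\frac{u_x(y)+u_x(y')}2+\frac{a\,|Q(y)-Q(y')|}{|F(y)-F(y')|},
\end{equation}
and $|F(y)-F(y')|=\eta b(r)/\theta$ since $R=1$. Also $(\log\rho)'=a\mu$, so
\begin{equation}\label{eq:geom}
\Big(\log\frac\ell\rho\Big)'=a\big(u[y,y']-\mu\big),\qquad
(\log\theta)'=-ah\big(u[0,y]-\mu\big)\le-\frac{ah(1+D)}8,
\end{equation}
by Lemma \ref{lem:out}. By Lemma \ref{lem:local}(a), each of $u_x(y)$, $u_x(y')$ and $u[y,y']$ differs from $1$ by at most $2\eta b(s)/\theta$.

\medskip\noindent\textbf{(i) The case $r<1$.} Write $\gamma=\gamma(r)$. From \eqref{eq:ratio},
\[
(\log R)'=\big(\log|F(y)-F(y')|\big)'-\mu-\gamma\Big(\log\frac\ell\rho\Big)'+(1+\gamma)(\log\theta)'.
\]
We have $a\gamma\ge1$ and $1-\mu=\frac12+D$. So Lemma \ref{lem:h} gives
\begin{align*}
\frac{u_x(y)+u_x(y')}2-\mu-a\gamma\big(u[y,y']-\mu\big)
&\le(1-a\gamma)(1-\mu)+\frac{4a\gamma\eta\,b(s)}\theta\\
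&\le-\frac{a(\gamma-\alpha)(1+D)}2+C\eta ah .
\end{align*}
By Lemmas \ref{lem:dQ} and \ref{lem:h},
\[
\frac{a\,|Q(y)-Q(y')|}{|F(y)-F(y')|}\le\frac{C\eta a(\gamma-\alpha)(1+D)}\theta\le C\eta a(\gamma-\alpha+h)(1+D).
\]
Combining these bounds with \eqref{eq:dF} and \eqref{eq:geom}, we obtain
\[
(\log R)'\le a(1+D)\Big[-\frac{\gamma-\alpha}2-\frac h8+C\eta(\gamma-\alpha+h)\Big].
\]
This is negative if $\eta$ is small, because $h>0$. So $R>1$ just before $t_*$, a contradiction.

\medskip\noindent\textbf{(ii) The case $r\ge1$.} Let $\tilde R=\theta|F(y)-F(y')|/(\eta M)$. Then $\tilde R\le R$ before $t_*$, and $\tilde R=1$ at $t_*$. By Lemma \ref{lem:h}, $1\le1/\theta\lesssim h$. Hence \eqref{eq:dF}, \eqref{eq:geom} and Lemma \ref{lem:dQ} give
\begin{align*}
(\log\tilde R)'&\le\frac12+D+\frac{2\eta}\theta+\frac{C\eta a(1+D)}\theta-\frac{ah(1+D)}8\\
&\le h(1+D)\Big(C+C\eta a-\frac a8\Big).
\end{align*}
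This is negative if $\eta$ is small and $a$ is large, which is again a contradiction.
\end{proof}

\subsection{Proofs of the regularity statements}

\begin{proof}[Proof of Theorem \ref{thm:long}]
We have $[F(0,\cdot)]_\alpha\le Ca[\omega_0]_\alpha$ and $\varepsilon=a^{-2}$. So, for $C_0$ large enough, $A=C_0a^3[\omega_0]_\alpha$ satisfies the hypothesis of Proposition \ref{prop:main} for all the smooth approximations of $\omega_0$. For these, the triple $(x,z,x)$ gives
\[
|F(z)-F(x)|\le32\eta M\le M/2\qquad\text{for }|z-x|\le\rho/2.
\]
The conclusion passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circle}(i)]
On $\T$ the function $u_x$ has mean zero. So Theorem \ref{thm:long} forces $(M/A)^a<2\pi$, and hence $u_x\le2A$ everywhere. By \eqref{eq:lag}, $\|\omega(t)\|_\infty\le e^{2At}\|\omega_0\|_\infty$. The solution is therefore global, and it keeps the regularity of its data.
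\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:focus}]
Since $\|\omega(t)\|_\infty$ grows, $H\Omega$ takes a positive value $M_0$. The set $\{H\Omega\ge M_0/2\}$ is bounded, because $H\Omega\in C^{1/a}\cap L^p$. Theorem \ref{thm:long} then shows that $(1-t)^{\beta+a}$ stays bounded away from zero as $t\to1$. Hence $\beta\le-a$.
\end{proof}

\section{The circle for general values of $a$}\label{sec:all}

\subsection{Blow-up below the threshold}

Following \cite{HQS}, we use the fact that the measure $|\omega|^{-a}dx$ is transported by the flow.

\begin{proof}[Proof of Theorem \ref{thm:circle}(ii)]
The solution stays odd, and $w=-\omega$ stays positive on $(0,\pi)$. For $0<x<\pi$,
\[
u(x)=\frac1{2\pi}\int_0^\pi w(y)\log\Big(1+\frac{2\sin x\sin y}{1-\cos(x-y)}\Big)dy\ge\frac{\sin x}{4\pi}\int_0^\pi w(y)\sin y\,dy.
\]
Let $\delta=(1-a\alpha)/2$ and $\phi(x)=\cot(x/2)^\delta$, so that $\phi'=-\delta\phi/\sin x$. By \eqref{eq:lag},
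\[
J(t):=\int_0^\pi\phi\,w^{-a}\,dx=\int_0^\pi\phi(X(t,x))\,(\sin x)^{-a\alpha}\,dx .
\]
This is positive, and it is finite because $\delta+a\alpha<1$. Differentiating gives
\[
J'\le-\frac{a\delta}{4\pi}\,J\int_0^\pi w\sin y\,dy .
\]
On $[\pi/4,\pi/2]$ we have $\phi\ge1$, so Jensen's inequality gives $\int_{\pi/4}^{\pi/2}w\ge cJ^{-1/a}$. Therefore $(J^{1/a})'\le-c$, and the lifespan is finite.
\end{proof}

\subsection{Data with two sign changes}

Let $a\ge1$ and $\alpha=1/a$, and let $\omega_0\neq0$ be as in Theorem \ref{thm:two}. The origin is fixed by the flow. With $\ell(t)=X(t,\ell_0)$, we have $\omega\le0$ on $[0,\ell]$ and $\omega\ge0$ on $[\ell-2\pi,0]$. The primitive $W(x)=\int_0^x\omega$ is periodic, with its maximum at $0$ and its minimum at $\ell$. Since
\begin{equation}\label{eq:W}
u_x(x)=\frac1\pi\,p.v.\!\int_\R\frac{W(x)-W(y)}{(x-y)^2}\,dy,
\end{equation}
we have $M(t):=u_x(t,0)\ge0$ and $u_x(t,\ell)\le0$. For $0<\gamma<\alpha$, define
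\[
\Psi_+=\int_0^\ell\frac{|\omega|}{x^{1+\gamma}}\,dx,\qquad\Psi_-=\int_{\ell-2\pi}^0\frac{|\omega|}{|x|^{1+\gamma}}\,dx .
\]

\begin{lemma}\label{lem:psi}
We have $\Psi_\pm'\le(1-a\gamma)M\Psi_\pm$ and $M\le2(\Psi_++\Psi_-)$.
\end{lemma}

\begin{proof}
The map $\omega(x)\mapsto-\omega(-x)$ preserves the equation and exchanges $\Psi_+$ with $\Psi_-$. So it suffices to prove the first inequality for $\Psi_+$. Let $w=-\omega\mathbf 1_{(0,\ell)}\ge0$. Differentiating in Lagrangian variables gives
\[
\Psi_+'=(1-a\gamma)M\Psi_++\int_0^\ell\frac{w\,\mathcal Lu}{x^{1+\gamma}}\,dx,
\]
where
\[
\mathcal Lu=(1+a)\big(u_x-u_x(0)\big)-a(1+\gamma)\Big(\frac ux-u_x(0)\Big).
\]
Split $u=v+\tilde v$, where $v'=-Hw$ and $v(0)=0$. Both parts are $C^1$, because $\omega$ vanishes at $0$ and $\ell$.

For $0<x<\ell$, integration by parts gives
\[
\tilde v''(x)=-\frac2\pi\int_\ell^\infty\frac{W(y)-W(\ell)}{(y-x)^3}\,dy-\frac2\pi\int_{-\infty}^0\frac{W(0)-W(y)}{(x-y)^3}\,dy\le0 .
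\]
Thus $\tilde v'(x)\le\tilde v(x)/x\le\tilde v'(0)$. Since $a\gamma<1$, it follows that $\mathcal L\tilde v\le0$ on $(0,\ell)$.

For the other part,
\[
v'(x)-v'(0)=\frac x\pi\,p.v.\!\int_0^\infty\frac{w(y)}{y(y-x)}\,dy .
\]
This operator multiplies $x^\zeta$ by $-\cot\pi\zeta$ when $0<\operatorname{Re}\zeta<1$. Averaging over $(0,x)$ multiplies $x^\zeta$ by $1/(1+\zeta)$. We apply Plancherel's theorem for the Mellin transform on $L^2(x^{-1-\gamma}dx)$, that is, on the line $\zeta=\gamma/2+i\xi$. It shows that $\int w\,\mathcal Lv\,x^{-1-\gamma}dx\le0$, provided that
\[
\operatorname{Re}\big(n(\xi)\cot\pi\zeta\big)\ge0,\qquad n(\xi)=1+a-\frac{a(1+\gamma)}{1+\zeta}.
\]
Now $\operatorname{Re}n\ge1-a\gamma>0$, and $\operatorname{Im}n$ has the sign of $\xi$. Hence
\[
\operatorname{Re}\big(n\cot\pi\zeta\big)=\frac{\sin(\pi\gamma)\operatorname{Re}n+\sinh(2\pi\xi)\operatorname{Im}n}{\cosh2\pi\xi-\cos\pi\gamma}\ge0 .
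\]
This proves the first inequality.

For $y>0$ we have $W(0)-W(y)\le\int_0^yw$. So the positive half-line contributes at most $\frac1\pi\int_0^\ell w/x\le2\Psi_+$ to \eqref{eq:W} at $x=0$. The negative half-line is treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $\tau(t)=\int_0^tM$. Since $\Psi_\pm(0)\le2\pi[\omega_0]_\alpha/(\alpha-\gamma)$, Lemma \ref{lem:psi} gives
\[
M(t)\le\frac{8\pi[\omega_0]_\alpha}{\alpha-\gamma}\,e^{(1-a\gamma)\tau(t)}\qquad\text{for every }0<\gamma<\alpha .
\]
At each time, choose $\gamma$ so that $1-a\gamma=1/(2+\tau)$. We obtain $\tau'\le8\pi e\,a\,[\omega_0]_\alpha(2+\tau)$. Hence $Y(t,0)=e^{-\tau/2}$ is bounded away from zero on bounded time intervals.

If the lifespan were finite, Lemma \ref{lem:convex} would give a zero $x_*$ of $\omega_0$ with $H\omega_0(x_*)>0$ and $Y(t,x_*)\to0$. By the hypothesis and the inequality $H\omega_0(\ell_0)\le0$, we must have $x_*=0$. This is a contradiction.

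Finally, a mean-zero function with exactly two zeros changes sign at both. After a translation it satisfies the hypotheses of the theorem.
\end{proof}

\section{The remaining range}\label{sec:open}

The natural conjecture is that Theorem \ref{thm:circle}(i) holds, as far as global existence is concerned, for every $a\ge1$. We have not proved this. For $1\le a<a_0$, and in particular for De Gregorio's model, our global result covers only the data of Theorem \ref{thm:two}. We have not computed $a_0$.

The size of $a$ matters at two main points. In Lemma \ref{lem:out}, the inward velocity $C\sqrt Q$ produced by the exterior must be absorbed by $\frac14+aQ$. In the proof of Proposition \ref{prop:main}, the term $Q/\eta$ must be a small fraction of $aQ$. Reaching $a=1$ seems to require an exact cancellation in place of these estimates.

On the line, we do not claim that the range of Theorem \ref{thm:profile} is maximal. Expanding singularities occur for smooth data when $a$ is slightly below $3/2$ \cite{HQS2}, so they can persist beyond $a\alpha=1$. For large $a$, Corollary \ref{cor:focus} shows that only expanding self-similar singularities can do so.

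\appendix

\section{Appendix}

\subsection{The commutator identity}

\begin{lemma}\label{lem:comm}
If $\omega\in C^\infty(\T)$ has mean zero, or if $\omega\in C_c^\infty(\R)$, and $u_x=H\omega$, then $H(u\omega_x)-uH\omega_x=Q$.
\end{lemma}

\begin{proof}
It suffices to evaluate both sides at $x=0$. Neither side changes when a constant is added to $u$. So we may write $u(y)=\int(e^{iky}-1)\,d\nu(k)$, where $|k|^j\nu$ is a finite measure for every $j\ge1$. Then $\omega=-\int|l|e^{ily}d\nu(l)$. Since $H$ has symbol $-i\sgn k$, the left-hand side equals $\iint P(k,l)\,d\nu\,d\nu$, where
\[
P(k,l)=\big(\sgn l-\sgn(k+l)\big)\,l|l| .
\]
The symmetrization of $P$ is $\min(|k|,|l|)^2\mathbf 1_{kl<0}$.

On the other hand, let $\Lambda=H\partial_y$ and $p=u[0,\cdot]$. Then $Q(0)=\frac1\pi\int p\Lambda p$. We have $p=\int p_k\,d\nu(k)$, where
\[
p_k(y)=\frac{e^{iky}-1}y=i\int_0^ke^{i\lambda y}\,d\lambda .
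\]
By Plancherel's theorem, $\frac1\pi\int p_k\Lambda p_l$ vanishes if $kl>0$, and it equals $2\int_0^{\min(|k|,|l|)}\lambda\,d\lambda$ if $kl<0$. The two sides therefore agree.
\end{proof}

\subsection{Estimates for divided differences}

Recall that $K_v(z,z')=u[v,z,z']$ and $\Sigma(v,\lambda)=[v-\lambda,v+\lambda]^2$, and that $\iint K_v^2=2\pi^2Q(v)$.

\begin{lemma}\label{lem:dd}
Let $u$ be smooth and $\lambda,\delta>0$.
\begin{enumerate}
\item[(i)] If $m(\cdot)$ is a nondecreasing modulus of continuity for $u_x$ on $[v-\lambda,v+\lambda]$, then
\[
\iint_{\Sigma(v,\lambda)}K_v^2\lesssim\int_0^{2\lambda}\frac{m(\tau)^2}\tau\,d\tau .
\]
\item[(ii)] If the oscillation of $u_x$ is at most $m$ on an interval containing $v$ and $[w-\delta,w+\delta]$, then
\[
\iint_{\R^2\setminus\Sigma(w,\lambda)}(K_w-K_v)^2\lesssim\Big(\frac1{\lambda^2}+\frac1{\lambda\delta}\Big)|v-w|^2Q(v)+\frac\delta\lambda\,m^2 .
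\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\tau=\max(|z-v|,|z'-v|)$. The set $\{v,z,z'\}$ has diameter between $\tau$ and $2\tau$, so $|K_v(z,z')|\le m(2\tau)/\tau$. The area element is $8\tau\,d\tau$, and the claim follows.

(ii) By symmetry in $z$ and $z'$, it suffices to integrate over $|z-w|\ge\lambda$. We use the identity
\[
K_w(z,z')-K_v(z,z')=\frac{w-v}{z-w}\,\big(K_v(z,z')-K_v(w,z')\big).
\]
The term $K_v(z,z')$ contributes $O(|v-w|^2Q(v)/\lambda^2)$. Since $\int_{|z-w|\ge\lambda}|z-w|^{-2}dz=2/\lambda$, it remains to prove that
\begin{equation}\label{eq:line}
|v-w|^2\int_\R K_v(w,z')^2\,dz'\lesssim\frac{|v-w|^2Q(v)}\delta+\delta m^2 .
\end{equation}
If $|z'-w|\le\delta$, then $|v-w||K_v(w,z')|=|u[w,z']-u[v,z']|\le m$. So this range contributes at most $2\delta m^2$. If $|z'-w|>\delta$, take any $z''$ with $|z''-w|\le\delta$ and write
\[
(z'-w)K_v(w,z')=(z'-z'')K_v(z',z'')+(z''-w)K_v(w,z'').
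\]
Since $|z'-z''|\le2|z'-w|$, this gives
\[
|v-w||K_v(w,z')|\le2|v-w||K_v(z',z'')|+\frac{\delta m}{|z'-w|}.
\]
Squaring, averaging in $z''$ and integrating in $z'$ yields \eqref{eq:line}.
\end{proof}

\end{document}
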